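\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{Manifolds cannot be decomposed into solenoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a form of the Hilbert--Smith conjecture in which no group acts: no topological manifold has an upper semicontinuous decomposition into solenoids. More generally, in a decomposition into $k$-dimensional compact connected abelian groups, a dense open set of the elements are tori. For orientable manifolds and $k=1$, the obstruction depends only on the \v Cech cohomology of the individual elements. Applied to a mapping torus, it recovers the Hilbert--Smith conjecture in all dimensions, with a short proof. The argument compares the twisted signatures of two compact hypersurfaces, one fixed in advance and the other lying close to a given element.

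MSC 2020 Primary: 54B15, 57S10, 57N15

MSC 2020 Secondary: 54F15, 55N25, 57N70, 57R20
\end{abstract}

\section{Introduction}

A \emph{decomposition} of a topological manifold $M$ will mean a proper continuous surjection $q:M\to X$ onto a locally compact Hausdorff space. Its \emph{elements} are the fibers $F_x=q^{-1}(x)$. This is the same thing as an upper semicontinuous decomposition of $M$ into compact sets. Manifolds are nonempty, Hausdorff and second countable, and have no boundary unless we say so. The space $X$ is then separable, metrizable and locally connected. We do not assume that it is finite-dimensional or that $q$ is open.

The orbits of a compact group form a decomposition, and the Hilbert--Smith conjecture predicts that these orbits are manifolds. The conjecture says that a locally compact group acting faithfully on a connected manifold is a Lie group. It reduces (see \cite[\S1]{pardon}) to the following statement about the $p$-adic integers, which was recently proved.

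\begin{theorem}[OpenAI \cite{openai}]\label{hs}
Every continuous action of $\Z_p$ on a connected manifold factors through a finite quotient.
\end{theorem}

Earlier cases include dimensions one and two (Montgomery--Zippin \cite{mz}), dimension three (Pardon \cite{pardon}), and Lipschitz actions (Repov\v s--\v S\v cepin \cite{rs}, building on Yang \cite{yang}).

One may ask whether Theorem \ref{hs} is really about groups, or whether a manifold simply cannot be filled by sets which look like the hypothetical orbits. The evidence has favored the first answer. Infinite $\Z_p$-orbits are Cantor sets, and, as Pardon recalls, Walsh \cite{walsh} decomposed every compact PL manifold of dimension at least three into Cantor sets. Connected homogeneous sets which are not manifolds can also fill a manifold: the plane has a decomposition into pseudo-arcs \cite{lewiswalsh}.

There is, however, another way to forget the group. The mapping torus of a generator of a $\Z_p$-action is decomposed into circles and solenoids. (A \emph{solenoid} is a one-dimensional compact connected abelian group other than the circle.) We show that in this form the obstruction survives the removal of the group.

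\begin{theorem}\label{groups}
Fix $k\geq1$. Let $q:M\to X$ be a decomposition of a manifold in which each element is homeomorphic to some compact connected abelian group of dimension $k$. Then $F_x$ is a torus for all $x$ in a dense open subset of $X$. In particular, no manifold has a decomposition into solenoids.
\end{theorem}

The group may depend on $x$, and no compatibility between the homeomorphisms is required. Thus there need be no flow, foliation or transverse structure on $M$ related to the decomposition. For $k=1$, even the topology of the elements can be forgotten, apart from their \v Cech cohomology.

\begin{theorem}\label{circles}
Let $q:M\to X$ be a decomposition of an orientable manifold in which each element has the rational cohomology of a circle. Then:\\
\indent i.\ $H^1(F_x;\Z)\cong\Z$ for all $x$ in a dense open subset of $X$.\\
\indent ii.\ If $M$ is connected and $\theta\in H^1(M;\Z)$ is nonzero on every element, then $\theta$ generates a subgroup of finite index in $H^1(F_x;\Z)$ for every $x$, and this index is bounded independently of $x$.
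\end{theorem}

Here the elements may have any dimension. Part (ii) has the following dynamical consequence, in which the powers of $f$ need not be equicontinuous.

\begin{corollary}\label{factor}
Let $f$ be a homeomorphism of a connected orientable manifold $V$, and let $\phi:V\to V'$ be a decomposition whose elements have the rational cohomology of a point. Suppose that $\Z_p$ acts continuously on $V'$ and that $\phi$ intertwines $f$ with the action of $1\in\Z_p$. Then the action on $V'$ factors through a finite quotient.
\end{corollary}

Taking $\phi$ to be the identity gives back Theorem \ref{hs}, which we do not use.

Decompositions whose elements have the shape of a circle or of another closed manifold were studied by Coram--Duvall \cite{coramduvall} and Daverman--Walsh \cite{davermanwalsh}, among others. There the cohomology of the elements is finitely generated by hypothesis, whereas for us finite generation is the conclusion.

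The closest earlier work is \cite{openai}. We take two ideas from it: playing a fixed integer against unbounded divisibility, and using Serre's theorem on odd spheres to move a multiple of a test map into a small open set. The proof in \cite{openai} splits a self-dual sheaf according to the characters of $\Z_p$ and evaluates the pieces in a Witt group of sheaves. We have no action with which to split anything, and we work instead with compact manifolds and signatures of Levine--Tristram type \cite{levine,tristram}. Our other ingredients are Novikov's codimension one signature argument \cite{novikov}, and Gromov's use of flat bundles over products of surfaces in his proof of the topological invariance of rational Pontryagin classes \cite{gromov}.

\subsection{Sketch of the argument}

We describe the proof of Theorem \ref{circles}(ii). After multiplying by a Euclidean space, $\dim M=n+1$ with $n$ odd. A based map $y:X^+\to S^n$ from the one-point compactification has a degree, obtained by evaluating $q^*y^*[S^n]\cup\theta$ on $M$. Fix a map $y_0$ of degree $D>0$. Suppose that $\theta$ is divisible by $d$ on some element, and hence over a neighborhood $U$ of its image in $X$. A multiple of $y_0$ is homotopic to a map $y_1$ supported in $U$.

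Choose a closed hypersurface $Y\subseteq\R^n\subseteq S^n$ carrying a flat Hermitian bundle of signature $c\ne0$. Up to a perturbation, the preimages of $Y$ under $y_0q$ and $y_1q$ are closed hypersurfaces $H_0,H_1\subseteq M$. The homotopy gives a bordism from several copies of $H_0$ to $H_1$. We twist all signatures by the bundle from $Y$ and by the flat line bundle with holonomy $\lambda^\theta$, where $|\lambda|=1$. Two facts are then in conflict when $d$ is large:
\begin{enumerate}
\item For transcendental $\lambda$, the bordism has signature zero. Indeed, it separates an open manifold which is a union of elements, and such a manifold has no twisted homology.
\item On $H_1$, the class $\theta$ is divisible by $d$. As a result, the signatures of bordisms ending in $H_1$ change by a computable amount when $\lambda$ is rotated through the angle $2\pi/d$.
\end{enumerate}
Together they express $2cD/d$ as a difference of two signatures of one compact manifold. Hence $d$ divides $2cD$.

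For Theorem \ref{groups}, we unwrap $k-1$ of the circle directions and treat them as extra Euclidean coordinates. Acyclicity then holds only at large scales, which is enough.

\section{Twisted signatures of hypersurfaces}\label{signatures}

This section concerns manifolds only. We use topological transversality in the following form \cite[Essay III, \S1]{ks}. A continuous map from an $m$-manifold to $\R^j$, with $m\neq4\neq m-j$, can be made transverse to $0$ by an arbitrarily small perturbation, relative to a closed set near which it is already transverse. The preimage of $0$ is then a submanifold with a product neighborhood.

A \emph{Hermitian local system} $E$ is a local system of finite-dimensional complex vector spaces with a parallel nondegenerate Hermitian form, possibly indefinite. If $B$ is a compact oriented $2j$-manifold with boundary, then $i^j$ times the intersection form on $H_j(B;E)$ is Hermitian. We denote its signature by $\sign(B;E)$. The usual consequences of Poincar\'e--Lefschetz duality hold: the signature vanishes on boundaries, is additive under gluing along closed boundary components, and is multiplicative under product with a closed even-dimensional manifold, up to a sign depending only on the dimensions.

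The following lemma is a form of Novikov's argument \cite{novikov}.

\begin{lemma}\label{novikov}
Let $W$ be an oriented $(2j+1)$-manifold with boundary, and let $E$ be a Hermitian local system on $W$. Suppose that $W=W_+\cup_BW_-$ is separated by a compact, properly embedded, bicollared hypersurface $B$. If $H_j(B;E)\to H_j(W;E)$ is zero, then $\sign(B;E)=0$.
\end{lemma}

\begin{proof}
Omit the coefficients, and let $K_\pm$ be the kernel of $i_\pm:H_j(B)\to H_j(W_\pm)$. For $b\in H_j(B)$, the pair $(i_+b,0)$ maps to zero in $H_j(W)$. By Mayer--Vietoris there is $b'\in H_j(B)$ with $i_+b'=i_+b$ and $i_-b'=0$. Hence $H_j(B)=K_++K_-$.

Let $b,b'\in K_+$. The image of $b$ in $H_j(\partial W_+)$ is $\partial z$ for some $z\in H_{j+1}(W_+,\partial W_+)$, so $b\cdot b'=\pm z\cdot i_+b'=0$. Thus $K_+$ is isotropic, and so is $K_-$. Modulo the radical of the form, one of these two subspaces has at least half the total dimension. The signature is therefore zero.
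\end{proof}

Fix an odd integer $\nu\geq5$. By Lemma \ref{flatbundle} below, there are a closed oriented $(\nu-1)$-manifold $Y$, an open embedding $Y\times\R\subseteq\R^\nu$, and a Hermitian local system $E$ on $Y$ with:
\begin{equation}
c:=\sign(Y;E)\neq0.
\end{equation}
For $\lambda\in S^1\subseteq\C$, let $\C_\lambda$ be the unitary local system on $S^1$ with holonomy $\lambda$. We use the same names for the pullbacks of $E$ and $\C_\lambda$. For a compact oriented $(\nu+1)$-manifold $B$ with boundary, equipped with a map to $Y\times S^1$, put:
\begin{equation}
\sigma_\lambda(B):=\sign(B;E\otimes\C_\lambda)\in\Z.
\end{equation}

\begin{lemma}\label{closed}
If $B$ is closed, then $\sigma_\lambda(B)$ takes the same value for all $\lambda\neq1$.
\end{lemma}

\begin{proof}
In oriented topological bordism, $\Omega_{\nu+1}(Y\times S^1)=\Omega_{\nu+1}(Y)\oplus\Omega_\nu(Y)$. The first summand is represented by manifolds whose map to $S^1$ is constant, for which $\lambda$ plays no role. The second is represented by products $B'\times S^1\to Y\times S^1$, whose twisted homology vanishes when $\lambda\neq1$.
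\end{proof}

We write $N^+$ for the one-point compactification of $N$, based at infinity, and we identify $S^\nu$ with $(\R^\nu)^+$.

\begin{definition}\label{slice}
Let $N$ be an oriented $(\nu+1)$-manifold with a map $\theta:N\to S^1$, and let $g:N^+\to S^\nu$ be a based map. On the open set $W=g^{-1}(Y\times\R)$, the map $g=(\pi,\rho):W\to Y\times\R$ is proper. A \emph{slice} of $g$ is the zero set of a function $\rho':W\to\R$ which is transverse to $0$ and satisfies $|\rho'-\rho|<1$. It is a closed oriented $\nu$-manifold, and it maps to $Y\times S^1$ by $(\pi,\theta)$.

Slices of a based homotopy $N^+\times[0,1]\to S^\nu$ are defined in the same way. We always take homotopies to be stationary near their ends. By relative transversality, any slices of the two ends are then joined by a slice of the homotopy, which is a compact bordism over $Y\times S^1$.
\end{definition}

Define an integer by:
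\begin{equation}
\delta(g,\theta):=\langle g^*[S^\nu]\cup\theta^*[S^1],[N]\rangle.
\end{equation}
We fix signs so that the two projections of $\R^\nu\times S^1$ have $\delta=1$ and have the positively oriented $Y\times S^1$ as a slice.

\begin{lemma}\label{sliceclass}
Every slice of $g$ represents $\delta(g,\theta)\,[Y\times S^1]$ in $\Omega_\nu(Y\times S^1)$.
\end{lemma}

\begin{proof}
Both classes depend only on the based homotopy class of $g$. Make $g$ transverse to $0\in\R^\nu$ and expand a small ball about $0$. We may then assume that $g^{-1}(\R^\nu)=\R^\nu\times L$, where $L$ is a closed oriented $1$-manifold and $g$ is the projection. Now $Y\times L$ is a slice, and on it $\theta$ is homotopic to a map factoring through $L$. The map $L\to S^1$ has total degree $\delta(g,\theta)$, and the degree determines its class in $\Omega_1(S^1)=\Z$.
\end{proof}

\section{Tools for decompositions with wild elements}\label{tools}

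Cohomology means \v Cech (equivalently, sheaf) cohomology, and homology is singular. We use continuity, proper base change, the Leray spectral sequence and the Vietoris--Begle theorem as in \cite{bredon}. In particular, a cohomology class on $F_x$ extends over a neighborhood of $x$, and a class which vanishes on $F_x$ vanishes over a neighborhood of $x$. For a compact metrizable space $F$, the group $H^1(F;\Z)=[F,S^1]$ is countable and torsion-free, and $H^1(F;\Z)\otimes\Q=H^1(F;\Q)$.

We write $A'\Subset A$ if $A'$ has compact closure in $A$. If $A$ is a manifold with boundary, the inclusion of such an $A'$ factors up to homotopy through a finite polyhedron, since $A$ has the homotopy type of a simplicial complex. For a space mapping to $X$, a subscript $U$ denotes the part lying over $U\subseteq X$.

\subsection{Quasibundles}

\begin{definition}\label{quasibundle}
A \emph{quasibundle of rank $k\geq1$} is a decomposition $q:M\to X$ of a connected oriented manifold, together with a map $r:M\to T^k$, such that:
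\begin{itemize}
\item[(Q1)] For each $x$, the map $r^*:H^*(T^k;\Q)\to H^*(F_x;\Q)$ is an isomorphism.
\item[(Q2)] Take any splitting of groups $T^k=S^1\times T^{k-1}$, write $r=(\theta,r')$, and let $\hat M\to M$ be the $\Z^{k-1}$-cover induced by $r'$. Then $H_*(\hat M_U;\theta^*\C_\lambda)=0$ for every open $U\subseteq X$ and every transcendental $\lambda\in S^1$.
\end{itemize}
\end{definition}

\begin{remark}\label{products}
Let $P$ be a manifold with boundary. The vanishing in (Q2) also holds for the part of $\hat M\times P$ over any open subset of $X\times P$. For products of open sets this is the K\"unneth theorem. These products form a basis closed under finite intersections, so the general case follows from Mayer--Vietoris and direct limits. In particular, the product of a quasibundle with $\R$ is a quasibundle.
\end{remark}

The next three lemmas produce quasibundles from the hypotheses of our theorems. The first is a Baire category argument of a kind which is standard in decomposition theory.

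\begin{lemma}\label{baire}
Suppose that every element of a decomposition has the rational cohomology ring of $T^k$. Then every nonempty open subset of $X$ contains a nonempty connected open set $U$ for which some map $r:M_U\to T^k$ satisfies (Q1).
\end{lemma}

\begin{proof}
Cover $X$ by countably many compact sets $K$ whose interiors form a basis. For each such $K$ and each $k$-tuple in $H^1(M_K;\Z)$, consider the set of $x\in K$ such that the tuple is linearly independent on $F_x$. This set is closed, because a linear relation on one element persists on nearby elements. These countably many closed sets cover $X$, so one of them contains a nonempty connected open subset $U$ of the given open set. The corresponding tuple defines $r$. On each element over $U$, the map $r^*$ is an isomorphism in degree one, and hence in all degrees.
\end{proof}

\begin{lemma}\label{rankone}
For $k=1$, (Q1) implies (Q2).
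\end{lemma}

\begin{proof}
Here $\hat M=M$. Regard modules over $\Lambda=\Q[t,t^{-1}]$ as local systems on $S^1$, and pull them back by $\theta$. Let $L$ be the dual of the local system $\Lambda/(t-1)^3$. It is an iterated extension of trivial systems, so (Q1) and the five lemma give $H^*(F_x;L)=H^*(S^1;L)$. These groups are concentrated in degrees $0$ and $1$, and are annihilated by $t-1$. By the Leray spectral sequence, $(t-1)^2$ annihilates $H^*(M_U;L)$ for every open $U$. By duality it annihilates $H_*(M_U;\Lambda/(t-1)^3)$. The long exact coefficient sequence now gives:
\begin{equation}\label{divisible}
(t-1)^2H_*(M_U;\Lambda)\subseteq(t-1)^3H_*(M_U;\Lambda).
\end{equation}

Let $U'\Subset U$ be open, and let $J$ be the image of $H_*(M_{U'};\Lambda)$ in $H_*(M_U;\Lambda)$. Since $M_{U'}\Subset M_U$, the module $J$ is finitely generated. By (\ref{divisible}) for $U'$, we have $(t-1)^2J\subseteq(t-1)^3J$. The same inclusion holds in the free module $J/\text{torsion}$, which must therefore be zero. The modules $J$ exhaust $H_*(M_U;\Lambda)$, so this is a torsion module. For transcendental $\lambda$, the $\Lambda$-module $\C_\lambda$ is a vector space over $\Q(t)$. Hence $H_*(M_U;\C_\lambda)=H_*(M_U;\Lambda)\otimes_\Lambda\C_\lambda=0$.
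\end{proof}

Recall that a $k$-dimensional compact connected abelian group $A$ is an inverse limit of $k$-tori $A_i$ under covering homomorphisms. Thus $A$ has the rational cohomology ring of $T^k$, and $H^1(A;\Z)$ is the character group of $A$.

\begin{lemma}\label{higherrank}
If each element is homeomorphic to a $k$-dimensional compact connected abelian group, then (Q1) implies (Q2).
\end{lemma}

\begin{proof}
The dual of $H_*(\hat M_U;\C_\lambda)$ is $H^*(M_U;r^*L)$, where $L$ is the local system on $S^1\times T^{k-1}$ dual to $\C_\lambda\otimes\C[\Z^{k-1}]$. By proper base change, it is enough to show that $H^*(F_x;r^*L)=0$ for each $x$.

Write $F_x=\varprojlim A_i$. The map $r|_{F_x}$ is homotopic to a projection followed by a homomorphism $A_i\to T^k$, and by (Q1) this homomorphism is a finite covering. For every $i'\geq i$, the group $\pi_1(A_{i'})$ therefore contains a nonzero multiple of the generator of $\pi_1(S^1)$. This element is central and acts on $L$ by a scalar different from $1$, so $H^*(A_{i'};L)=0$. Now pass to the limit.
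\end{proof}

\subsection{Maps to spheres}

Let $(q,r)$ be a quasibundle of rank $k$, and put $n=\dim M-k$. For $\xi\in H^n_c(X;\Q)$, define:
\begin{equation}
\deg\xi:=\langle q^*\xi\cup r^*[T^k],[M]\rangle.
\end{equation}
The \emph{degree} of a based map $y:X^+\to S^n$ is the integer $\deg y^*[S^n]$.

\begin{lemma}\label{topclass}
For every nonempty connected open $U\subseteq X$, the map $\deg:H^n_c(U;\Q)\to\Q$ is an isomorphism.
\end{lemma}

\begin{proof}
The classes pulled back by $r$ define a map $\bigoplus_jH^j(T^k;\Q)\otimes\Q_X[-j]\to Rq_*\Q_M$. It is an isomorphism on stalks by (Q1). Hence:
\begin{equation}
H^*_c(U;\Q)\otimes H^*(T^k;\Q)\xrightarrow{\sim}H^*_c(M_U;\Q).
\end{equation}
The elements are connected, so $M_U$ is a connected oriented $(n+k)$-manifold. The right side therefore vanishes above degree $n+k$, and is $\Q$ in that degree. The lemma follows by comparing top degrees.
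\end{proof}

Let $[a]:S^n\to S^n$ denote a based map of degree $a$. The next lemma adapts the odd sphere argument of \cite{openai}.

\begin{lemma}\label{serre}
Suppose that $n\geq3$ is odd. Then there is a based map $y_0:X^+\to S^n$ of positive degree. For any such $y_0$ and any nonempty connected open $U\subseteq X$, there is $a\geq1$ such that $[a]y_0$ is based homotopic to a map $y_1$ which factors through the collapse $X^+\to U^+$.
\end{lemma}

\begin{proof}
By Serre's theorem \cite{serre}, the reduced mapping telescope of $S^n\xrightarrow{[2]}S^n\xrightarrow{[3]}S^n\xrightarrow{[4]}\cdots$ is a $K(\Q,n)$. It thus represents reduced \v Cech cohomology on based compact metrizable spaces \cite{huber}. A map or homotopy with compact domain lands in a finite part of the telescope. So, on such a space, every rational class of degree $n$ has a positive multiple of the form $y^*[S^n]$. Moreover, two maps to $S^n$ giving the same rational class become based homotopic after composition with some $[b]$, $b\geq1$.

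By Lemma \ref{topclass}, we can now choose $y_0$ of some degree $D>0$, and $y'$ of some degree $D'>0$ factoring through $U^+$. By Lemma \ref{topclass} for $X$, the maps $[D']y_0$ and $[D]y'$ give the same rational class. Take $a=bD'$ and $y_1=[bD]y'$ for a suitable $b$.
\end{proof}

\section{Bounded divisibility in quasibundles}\label{main}

All the results of the introduction follow from the next statement.

\begin{theorem}\label{bounded}
For every quasibundle there is an integer $\Delta>0$ such that:
\begin{equation}
\Delta\cdot H^1(F_x;\Z)\subseteq r^*H^1(T^k;\Z)\qquad\text{for all }x\in X.
\end{equation}
In particular, $H^1(F_x;\Z)\cong\Z^k$ for all $x$.
\end{theorem}

The proof occupies Sections \ref{stepone}--\ref{stepfive}. A reader interested only in $k=1$ may take $N=M$ and $l=0$ below, and ignore $u$ and $\epsilon$.

\subsection{Step 1: Choice of the constant}\label{stepone}

By Remark \ref{products}, we may multiply $M$ and $X$ by a Euclidean space, and so assume that $n=\dim M-k$ is odd and at least $5$. Choose $e\in\{0,1\}$ so that $l=k-1+e$ is even, and put $\nu=n+l$. Take $Y$, $E$ and $c$ as in Section \ref{signatures} for this $\nu$. Fix a based map $y_0:X^+\to S^n$ of degree $D>0$, and set:
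\begin{equation}
\Delta:=2|c|D.
\end{equation}

We shall prove the following assertion:
\begin{itemize}
\item[$(*)$] If a primitive class $\theta\in H^1(T^k;\Z)$ becomes divisible by $d\geq2$ in $H^1(F_x;\Z)$ for some $x$, then $d$ divides $\Delta$.
\end{itemize}
This suffices. By (Q1), any nonzero $\xi\in H^1(F_x;\Z)$ has the form $(b/d)\theta$, with $\theta$ primitive, $d\geq1$ and $\gcd(b,d)=1$. Then $\theta/d$ is an integral combination of $\xi$ and $\theta$. So $d$ divides $\Delta$ by $(*)$, and $\Delta\xi\in\Z\theta$.

\subsection{Step 2: Unwrapping the other circles}\label{steptwo}

Fix $\theta$, $d$ and $x$ as in $(*)$. Split $T^k=S^1\times T^{k-1}$ so that $\theta$ is the class of the first projection, and write $r=(\theta,r')$ as in (Q2). By continuity of cohomology, there are a connected open neighborhood $U$ of $x$ and a map $\theta':M_U\to S^1$ with:
\begin{equation}\label{root}
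\theta|_{M_U}\simeq(\theta')^d.
\end{equation}

Let $N=\hat M\times\R^e$, a manifold of dimension $\nu+1$. We keep the names $q$, $\theta$ and $\theta'$ for the maps induced on $N$ and $N_U$. A lift of $r'$ and the coordinate on $\R^e$ together give a map $u:N\to\R^l$. The group $\Z^l$ acts freely on $N$ with quotient $M\times T^e$, the map $u$ is equivariant, and $(q,u):N\to X\times\R^l$ is proper. A based map $y:X^+\to S^n$ and a number $\epsilon>0$ therefore define a based map:
\begin{equation}
g_\epsilon(y):=(yq)\wedge(\epsilon u):N^+\to S^n\wedge S^l=S^\nu.
\end{equation}

The generator of $H^l_c(\R^l;\Z)$ comes from the open unit cube, and this cube embeds in $T^l$. Its preimage in $N$ embeds in $M\times T^e$, and we may compute $\delta(g_\epsilon(y),\theta)$ there. For a suitable orientation of $N$, we obtain:
\begin{equation}\label{degrees}
\delta(g_\epsilon(y),\theta)=\deg y\qquad\text{for all }y\text{ and }\epsilon.
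\end{equation}

\subsection{Step 3: Homotopies on $X$ contribute no signature}

\begin{lemma}\label{vanishing}
Let $y_t:X^+\to S^n$ be a based homotopy, and let $\lambda\in S^1$ be transcendental. For all sufficiently small $\epsilon$, every slice $B$ of the homotopy $g_\epsilon(y_t)$ has $\sigma_\lambda(B)=0$.
\end{lemma}

\begin{proof}
Write $G_\epsilon:N\times[0,1]\to S^\nu$ for the homotopy. Every slice lies in $G_\epsilon^{-1}(Y\times(-1,1))$ and separates $G_\epsilon^{-1}(Y\times\R)$. By Lemma \ref{novikov}, it is enough to show that the following map is zero for small $\epsilon$:
\begin{equation}\label{tozero}
H_*\bigl(G_\epsilon^{-1}(Y\times(-1,1));E\otimes\C_\lambda\bigr)\to H_*\bigl(G_\epsilon^{-1}(Y\times\R);E\otimes\C_\lambda\bigr).
\end{equation}

For $A\subseteq\R^n$ and $C\subseteq\R^l$, let $N(A,C)$ be the set of $(z,t)\in N\times[0,1]$ with $y_t(q(z))\in A$ and $u(z)\in C$. We first claim that for open sets $A'\Subset A$ there is $R<\infty$ such that, for every $C$, the map
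\begin{equation}\label{filling}
H_*(N(A',C);\C_\lambda)\to H_*(N(A,C^R);\C_\lambda)
\end{equation}
is zero. Here $C^R$ is the $R$-neighborhood of $C$.

The singular chain complex of $N(A,\R^l)$ with coefficients in $\C_\lambda$ is a nonnegatively graded complex of free $\C[\Z^l]$-modules. It is acyclic by Remark \ref{products}, so it has a $\Z^l$-equivariant contraction $s$. Also $N(A',\R^l)/\Z^l\Subset N(A,\R^l)/\Z^l$. The inclusion of the compact closure of the former set into the latter is thus homotopic to a map factoring through a finite polyhedron $P$. Lift this factorization and homotopy to the $\Z^l$-covers. A cycle in $N(A',C)$ is then homologous to the image of a simplicial cycle in the cover of $P$, by a homology on which $u$ stays within a fixed distance of $C$. This cover has finitely many orbits of simplices, so applying $s$ to their images also changes $u$ by a bounded amount. This proves the claim.

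Suppose now that (\ref{tozero}) is nonzero for each term of a sequence $\epsilon_i\to0$. For open $O\subseteq Y\times\R$, put $h^{(i)}_*(O)=H_*(G_{\epsilon_i}^{-1}(O);E\otimes\C_\lambda)$ and:
\begin{equation}
h_*(O):=\varinjlim_{O'\Subset O}\ \Bigl(\prod_ih^{(i)}_*(O')\Bigm/\bigoplus_ih^{(i)}_*(O')\Bigr),
\end{equation}
where $O'$ is open. The functor $h_*$ commutes with increasing unions. It also has Mayer--Vietoris sequences. Indeed, the operations in its definition are exact, and for $O_1'\Subset O_1$ and $O_2'\Subset O_2$ the sets $O_1'\cup O_2'$ and $O_1'\cap O_2'$ are cofinal among the relatively compact open subsets of $O_1\cup O_2$ and $O_1\cap O_2$.

Let $O\subseteq Y\times\R$ be an open coordinate box in $\R^n\times\R^l$. The system $E$ is trivial on $O$. Given open boxes $A'\times C'\Subset A\times C\Subset O$, the $R$-neighborhood of $\epsilon_i^{-1}C'$ lies in $\epsilon_i^{-1}C$ for all large $i$. The vanishing of (\ref{filling}) thus shows that $h_*(O)=0$. Boxes form a basis closed under finite intersections, so $h_*(Y\times\R)=0$.

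However, after passing to a subsequence, the maps (\ref{tozero}) are nonzero in one fixed degree. A sequence of classes with nonzero images represents a nonzero element of $h_*(Y\times\R)$. This is a contradiction.
\end{proof}

\subsection{Step 4: A bordism into the neighborhood of $F_x$}

Choose $\alpha\in(0,1/d)$ such that $\lambda_1=e^{2\pi i\alpha}$ is transcendental, and put $\lambda_2=e^{2\pi i(\alpha+1/d)}$. Then $\lambda_2$ is also transcendental, and $\lambda_1^d=\lambda_2^d$.

Apply Lemma \ref{serre} to $y_0$ and $U$. We obtain $a\geq1$ and a homotopy from $[a]y_0$ to a map $y_1$ factoring through $U^+$. We take $[a]$ to be the map which sends each of $a$ disjoint open balls onto $\R^n$ by an orientation-preserving homeomorphism, and sends everything else to infinity. Let $\kappa_j$ agree with $[a]$ on the $j$th ball and send everything else to infinity. Each $\kappa_j$ is based homotopic to the identity, which gives a homotopy from $y_0$ to $\kappa_jy_0$. Fix $\epsilon$ so small that Lemma \ref{vanishing} applies to all $a+1$ of these homotopies, for both $\lambda_1$ and $\lambda_2$.

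Let $H_0$ and $H_1$ be slices of $g_\epsilon(y_0)$ and $g_\epsilon(y_1)$, and choose a slice of each $g_\epsilon(\kappa_jy_0)$. The disjoint union of these last $a$ slices is a slice of $g_\epsilon([a]y_0)$. Gluing slices of the $a+1$ homotopies, we obtain a bordism $B$ over $Y\times S^1$ from $a$ copies of $H_0$ to $H_1$, with:
\begin{equation}\label{bzero}
\sigma_{\lambda_1}(B)=\sigma_{\lambda_2}(B)=0.
\end{equation}

\subsection{Step 5: Closing up the bordism}\label{stepfive}

By (\ref{degrees}) and Lemma \ref{sliceclass}, there is a bordism $B_0$ over $Y\times S^1$ from $D$ copies of $Y\times S^1$ to $H_0$.

The map $g_\epsilon(y_1)$ factors through $N_U^+$. By (\ref{root}) and (\ref{degrees}), the integer $D_1=\delta(g_\epsilon(y_1),\theta')$, computed in $N_U$, satisfies:
\begin{equation}\label{count}
dD_1=aD.
\end{equation}
Lemma \ref{sliceclass}, applied to $N_U$ and $\theta'$, gives a bordism $B_1$ from $H_1$ to $D_1$ copies of $Y\times S^1$. Compose its map to $S^1$ with $z\mapsto z^d$. By (\ref{root}), after a homotopy the resulting map agrees with $\theta$ on $H_1$. The local system $\C_\lambda$ on $B_1$ depends only on $\lambda^d$, so:
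\begin{equation}\label{bone}
\sigma_{\lambda_1}(B_1)=\sigma_{\lambda_2}(B_1).
\end{equation}

Finally, let $P_d$ be the sphere with $d+1$ holes, mapped to $S^1$ so that it is a bordism from $(S^1,z\mapsto z^d)$ to $d$ copies of $(S^1,\operatorname{id})$. Lemma \ref{planar} below and multiplicativity give:
\begin{equation}\label{jump}
\sigma_{\lambda_1}(Y\times P_d)-\sigma_{\lambda_2}(Y\times P_d)=\pm2c.
\end{equation}

Glue together, in order, $a$ copies of $B_0$, then $B$, then $B_1$, and then $D_1$ copies of $Y\times P_d$. The result is a bordism from $aD$ copies of $Y\times S^1$ to $dD_1$ copies of $Y\times S^1$, all mapped by the identity. By (\ref{count}) we can glue its two ends to each other, obtaining a closed oriented manifold over $Y\times S^1$. Lemma \ref{closed}, additivity, and (\ref{bzero}), (\ref{bone}), (\ref{jump}) give:
\begin{equation}
0=a\bigl(\sigma_{\lambda_1}(B_0)-\sigma_{\lambda_2}(B_0)\bigr)\pm2cD_1.
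\end{equation}
Dividing by $a$ and using (\ref{count}), we find:
\begin{equation}
\frac{2cD}{d}=\mp\bigl(\sigma_{\lambda_1}(B_0)-\sigma_{\lambda_2}(B_0)\bigr)\in\Z.
\end{equation}
This proves $(*)$, and with it Theorem \ref{bounded}.\qed

\subsection{The results of the introduction}

\begin{proof}[Proof of Theorem \ref{circles}]
For (i), Lemmas \ref{baire} and \ref{rankone} show that every nonempty open subset of $X$ contains a nonempty open set over which $q$ is a quasibundle of rank one. Theorem \ref{bounded} applies over each such set, and their union is dense and open.

For (ii), represent $\theta$ by a map $r:M\to S^1$. Since $H^1(F_x;\Z)$ is torsion-free, (Q1) holds. Now apply Lemma \ref{rankone} and Theorem \ref{bounded}. The index divides $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Suppose first that $M$ is orientable. Lemmas \ref{baire} and \ref{higherrank} and Theorem \ref{bounded} give $H^1(F_x;\Z)\cong\Z^k$ on a dense open set. A compact abelian group with character group $\Z^k$ is a torus.

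In general, decompose the orientation double cover of $M$ into the components of the preimages of the $F_x$. By monotone-light factorization, this is a decomposition, with quotient $X'$ say. The space $X$ is the quotient of $X'$ by the deck involution, so $X'\to X$ is an open surjection. A connected finite cover of a group $A=\varprojlim A_i$ is pulled back from a connected cover of some $A_i$. It is therefore a $k$-dimensional compact connected abelian group having $A$ as a quotient, and if it is a torus then so is $A$. Apply the orientable case to $X'$ and project to $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{factor}]
Replacing $f$ by $f^2$ and $\Z_p$ by $2\Z_p$, we may assume that $f$ preserves orientation. Let $M$ be the mapping torus of $f$, with projection $\theta:M\to S^1$. The map $\phi$ induces a decomposition $q:M\to V'/\Z_p$. The element over an orbit $O$ maps, with rationally acyclic fibers, onto the mapping torus of $1\in\Z_p$ acting on $O$. The latter is a circle or a solenoid. By the Vietoris--Begle theorem, every element is a rational cohomology circle on which $\theta$ is nonzero.

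If $O$ has at least $p^j$ points, then it maps equivariantly onto $\Z/p^j$, so $\theta$ is divisible by $p^j$ on the corresponding element. Theorem \ref{circles}(ii) therefore bounds the sizes of the orbits, and some $p^j\Z_p$ acts trivially.
\end{proof}

To recover Theorem \ref{hs} for a nonorientable manifold, apply the corollary to the induced action on the total space of its orientation line bundle.

\begin{remark}
Connectedness of the groups in Theorem \ref{groups} is essential: the product of one of Walsh's decompositions with $T^k$ has all its elements homeomorphic to $\Z_p\times T^k$. We do not know whether commutativity is essential. Our proof detects the fundamental class of an element through its first cohomology, and so does not see a semisimple factor.
\end{remark}

\section{Two signature computations on surfaces}

Both facts in this section are known. The construction in the first is Gromov's \cite{gromov}.

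\begin{lemma}\label{flatbundle}
For every odd $\nu\geq3$, there are a closed oriented $(\nu-1)$-manifold $Y$, an open embedding $Y\times\R\subseteq\R^\nu$, and a Hermitian local system $E$ on $Y$ with $\sign(Y;E)=\pm2^{\nu-1}$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a closed hyperbolic surface of genus two, and lift its holonomy to $\operatorname{SL}_2(\R)$. The resulting flat plane bundle has Euler number $\pm1$. Its area form gives a Hermitian form of type $(1,1)$ on its complexification $E_1$. By the twisted signature formula of Atiyah, Lusztig and Meyer \cite{atiyah,lusztig,meyer}, the signature of a flat $\operatorname{SL}_2(\R)$-bundle over a closed surface is, up to sign, four times its Euler number. Thus $\sign(\Sigma;E_1)=\pm4$.

Write $\nu=2j+1$. Let $Y=\Sigma^j$, and let $E$ be the external tensor product of $j$ copies of $E_1$. Its signature is $\pm4^j$. A bicollar gives an open embedding $\Sigma\times\R\subseteq\R^3$. Inductively, we get open embeddings $\Sigma^{j}\times\R\subseteq\Sigma^{j-1}\times\R^3\subseteq\R^{2j-1}\times\R^2$.
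\end{proof}

\begin{lemma}\label{planar}
Let $P_d$ be the surface of Section \ref{stepfive}. If $\lambda=e^{2\pi i\alpha}$ with $0<\alpha<1$ and $d\alpha\notin\Z$, then:
\begin{equation}
\sign(P_d;\C_\lambda)=\pm\bigl(d-1-2\lfloor d\alpha\rfloor\bigr),
\end{equation}
with a sign independent of $\alpha$.
\end{lemma}

\begin{proof}
Consider a rank one unitary local system on a punctured sphere, with monodromies $e^{2\pi i\mu_s}$ about the punctures, where $0<\mu_s<1$. By Deligne--Mostow \cite[Corollary 2.21]{dm}, its Hermitian intersection form has type:
\begin{equation}
\Bigl(\sum_s\mu_s-1,\ \sum_s(1-\mu_s)-1\Bigr).
\end{equation}
For one of the two orientations of $P_d$, the exponents are $\alpha$, repeated $d$ times, and $1+\lfloor d\alpha\rfloor-d\alpha$. The type is therefore $(\lfloor d\alpha\rfloor,\ d-1-\lfloor d\alpha\rfloor)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{atiyah}
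M.~F. Atiyah.
\newblock The signature of fibre-bundles.
\newblock In {\em Global Analysis (Papers in Honor of K. Kodaira)}, pages 73--84. Univ. Tokyo Press, 1969.

\bibitem{bredon}
G.~E. Bredon.
\newblock {\em Sheaf theory}.
\newblock Springer, second edition, 1997.

\bibitem{coramduvall}
D.~Coram and P.~Duvall.
\newblock Mappings from $S^3$ to $S^2$ whose point inverses have the shape of a circle.
\newblock {\em General Topology Appl.}, 10:239--246, 1979.

\bibitem{davermanwalsh}
R.~J. Daverman and J.~J. Walsh.
\newblock Decompositions into codimension-two manifolds.
\newblock {\em Trans. Amer. Math. Soc.}, 288:273--291, 1985.

\bibitem{dm}
P.~Deligne and G.~D. Mostow.
\newblock Monodromy of hypergeometric functions and non-lattice integral monodromy.
\newblock {\em Publ. Math. IH\'ES}, 63:5--89, 1986.

\bibitem{gromov}
M.~Gromov.
\newblock Positive curvature, macroscopic dimension, spectral gaps and higher signatures.
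\newblock In {\em Functional analysis on the eve of the 21st century, Vol.~II}, Progr. Math. 132, pages 1--213. Birkh\"auser, 1996.

\bibitem{huber}
P.~J. Huber.
\newblock Homotopical cohomology and \v Cech cohomology.
\newblock {\em Math. Ann.}, 144:73--76, 1961.

\bibitem{ks}
R.~C. Kirby and L.~C. Siebenmann.
\newblock {\em Foundational essays on topological manifolds, smoothings, and triangulations}.
\newblock Annals of Mathematics Studies 88. Princeton University Press, 1977.

\bibitem{levine}
J.~Levine.
\newblock Knot cobordism groups in codimension two.
\newblock {\em Comment. Math. Helv.}, 44:229--244, 1969.

\bibitem{lewiswalsh}
W.~Lewis and J.~J. Walsh.
\newblock A continuous decomposition of the plane into pseudo-arcs.
\newblock {\em Houston J. Math.}, 4:209--222, 1978.

\bibitem{lusztig}
G.~Lusztig.
\newblock Novikov's higher signature and families of elliptic operators.
\newblock {\em J. Differential Geom.}, 7:229--256, 1972.

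\bibitem{meyer}
W.~Meyer.
\newblock {\em Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln}.
\newblock Bonner Math. Schriften 53, 1972.

\bibitem{mz}
D.~Montgomery and L.~Zippin.
\newblock {\em Topological transformation groups}.
\newblock Interscience, 1955.

\bibitem{novikov}
S.~P. Novikov.
\newblock On manifolds with free abelian fundamental group and their application.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 30:207--246, 1966.

\bibitem{openai}
OpenAI.
\newblock The Hilbert--Smith conjecture in every finite dimension.
\newblock Preprint, 23 September 2026. \texttt{github.com/openai/math}.

\bibitem{pardon}
J.~Pardon.
\newblock The Hilbert--Smith conjecture for three-manifolds.
\newblock {\em J. Amer. Math. Soc.}, 26:879--899, 2013.

\bibitem{rs}
D.~Repov\v s and E.~\v S\v cepin.
\newblock A proof of the Hilbert--Smith conjecture for actions by Lipschitz maps.
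\newblock {\em Math. Ann.}, 308:361--364, 1997.

\bibitem{serre}
J.-P. Serre.
\newblock Groupes d'homotopie et classes de groupes ab\'eliens.
\newblock {\em Ann. of Math. (2)}, 58:258--294, 1953.

\bibitem{tristram}
A.~G. Tristram.
\newblock Some cobordism invariants for links.
\newblock {\em Proc. Cambridge Philos. Soc.}, 66:251--264, 1969.

\bibitem{walsh}
J.~J. Walsh.
\newblock Light open and open mappings on manifolds. II.
\newblock {\em Trans. Amer. Math. Soc.}, 217:271--284, 1976.

\bibitem{yang}
C.-T. Yang.
\newblock $p$-adic transformation groups.
\newblock {\em Michigan Math. J.}, 7:201--218, 1960.

\end{thebibliography}

\end{document}
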